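\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}

\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Gbf}{\mathbf{G}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\kfrak}{\mathfrak{k}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\Sbar}{\overline{S}}
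\newcommand{\Tbar}{\overline{T}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bsh}{\backslash}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{On Ramification Gaps for Shimura Varieties and Kuga Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a multisection of a $\rho$-rigid Kuga variety of higher rank is either special, or has a discriminant whose volume is at least a constant times its degree. For Siegel modular varieties of genus at least four, and for most other irreducible types of higher rank, we prove such a bound for every finite cover that is not \'etale. This is an analogue of Minkowski's discriminant bound. The constants do not depend on the level.
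\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $S$ be a connected Shimura variety of neat level and $M\to S$ a Kuga variety without constant part. The special subvarieties of $M$ that are finite over $S$ and dominate it are the torsion multisections, and these are \'etale over $S$. We ask whether they are isolated among all multisections. For a cover $Y\to S$ of degree $d$ with discriminant divisor $\Disc(Y)$, we measure the distance from being \'etale by the \emph{ramification density}
$$\eta(Y)=\frac{\vol(\Disc(Y))}{d\cdot\vol(S)}.$$

\begin{question}\label{question}
Is $\eta(Y)$ bounded away from zero when $Y$ runs through the non-special multisections of $M$? Is this true even when $Y$ runs through all connected ramified covers of $S$?
\end{question}

The second part can be read in two ways.

(\emph{Form-1}) The number $\eta$ corresponds to the logarithm of the root discriminant of a number field. Does Minkowski's lower bound hold for the finite extensions of a field of automorphic functions?

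(\emph{Form-2}) Let $Z\subset S$ be a divisor, and let $\pi_1(S-Z)$ act transitively on a finite set. If the meridians of $Z$ move only a small proportion of the points, must they act trivially?

\medskip

K.~Chen \cite{chen}, extending the work of L.~Clozel and E.~Ullmo \cite{clozel-ullmo}, studied the limits of $\rho$-rigid special subvarieties of Kuga varieties, with the Andr\'e-Oort conjecture in view. For Kuga varieties of abelian type that conjecture now follows from \cite{gao} and \cite{tsimerman}; see \cite{richard-yafaev} and \cite{bcgt} for recent results beyond it. These works describe how special subvarieties meet a fixed variety. They do not say how close a varying non-special subvariety can come to being special. The earlier results nearest to Question \ref{question} are of two kinds.

(1) The case $\eta=0$. An \'etale multisection is torsion, by theorems of T.~Shioda \cite{shioda}, A.~Silverberg \cite{silverberg}, and in general N.~Mok and W.-K.~To \cite{mok-to}. Mok \cite{mok-aspects} also proposed to bound Mordell-Weil ranks over a ramified cover by the volume of the ramification divisor. That volume is $\eta d\vol(S)$, which may be large even when $\eta$ is small.

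(2) The stability of covers in topology. I.~Dinur and R.~Meshulam \cite{dinur-meshulam} studied when a near covering is close to a true one. M.~Fr\k{a}czyk and B.~Lowe \cite{fraczyk-lowe} obtained a result of this type for branched covers of octonionic hyperbolic manifolds. Our covers are algebraic, but their branch loci may have arbitrarily large volume, and we ask that the ramification vanish altogether.

We know of no earlier lower bound for $\eta$ that is independent of the degree. The contents of the paper are as follows.

(1) Section 1 recalls what we need about compactifications of Shimura varieties and about Kuga varieties.

(2) Section 2 discusses the ramification density and the domains that we call admissible. Our main result is the following.

\begin{theorem}\label{main-theorem}
Let $S=\Gamma\bsh D$ be a connected Shimura variety of dimension $n$, with semi-simple $\Qbb$-group $\Gbf$ and neat arithmetic subgroup $\Gamma$.

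(A) Suppose that $D$ is irreducible, of type $\mathrm{I}_{p,q}$ with $p,q\geq4$, or $\mathrm{II}_k$ with $k\geq 6$, or $\mathrm{III}_g$ with $g\geq4$, or of one of the two exceptional types. There is a constant $c(D)>0$, depending only on $D$, such that every connected cover $Y\to S$ is either \'etale or satisfies $\eta(Y)\geq c(D)$.

(B) Suppose that every $\Qbb$-simple factor of $\Gbf$ has real rank at least $2$, and let $M\to S$ be a $\rho$-rigid Kuga variety. Then every multisection $Y\subset M$ is either special or satisfies $\eta(Y)\geq\frac1{2n}$. For the universal abelian variety of dimension $g\geq2$ and its fiber powers, the bound can be taken to be $\frac{1}{g+1}$.
\end{theorem}

In the Siegel case, a discriminant cut out by a modular form of weight $k$ gives $\eta=k/((g+1)d)$. So (B) says that $k\geq d$ for a non-torsion multisection. For $g\geq4$, (A) says that $k\geq c_gd$ for any ramified cover.

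\begin{corollary}\label{main-corollary}
(1) In case (A), let $Z$ be an effective divisor on $S$. Up to isomorphism there are only finitely many connected ramified covers with $\Disc(Y)\leq Z$, all degrees taken together.

(2) In case (A), let $Z\subset S$ be a reduced divisor, and let $\pi_1(S-Z)$ act transitively on $d$ letters. Suppose that each meridian of $Z$ moves at most $\epsilon d$ letters, where $\epsilon\vol(Z)<c(D)\vol(S)$. Then the action factors through $\pi_1(S)$.

(3) In case (B), the Mordell-Weil group $M(\Cbb(Y))$ is finite for every connected cover $Y\to S$ with $\eta(Y)<\frac1{2n}$.
\end{corollary}

(3) Section 3 proves (A). We show that the normal bundle of every hypersurface of $S$ has uniformly positive degree against certain products of nef classes. On a cover, the Hodge index theorem bounds the same degree from above in terms of $\eta$. The degenerate nef classes are modeled on Mok's integral formula on the characteristic bundle \cite{mok-metric}. The use of the Hodge index theorem to bound the degree of a cover goes back to M.~Nori \cite{nori}.

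(4) Section 4 proves (B). A suitable component of Griffiths' infinitesimal invariant \cite{griffiths} of the multisection has negative weight along geodesic discs, so it must have many poles. The poles occur only on the ramification divisor.

This is not a complete answer to Question \ref{question}. We prove nothing in real rank one. Part (A) leaves out the reducible domains, type IV, and the remaining members of the classical series. We do not compute $c(D)$.

\subsection*{Convention}
Varieties are over $\Cbb$. A \emph{connected cover} of $S$ is a finite surjective morphism $Y\to S$ with $Y$ normal and irreducible. We write line bundles additively in intersection numbers, and we omit pull-backs when the map is clear.

\section{Preliminaries}

Let $\Gbf$ be a connected semi-simple $\Qbb$-group without compact $\Qbb$-factors. Put $G=\Gbf(\Rbb)^+$, and let $K\subset G$ be a maximal compact subgroup; it is connected. We assume that $D=G/K$ is Hermitian, of complex dimension $n$, with base point $o$. Write
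$$\Lie G_\Cbb=\kfrak_\Cbb\oplus\pfrak^+\oplus\pfrak^-,\qquad T=\pfrak^+=T_oD.$$
For a neat arithmetic subgroup $\Gamma\subset G$ put $S=\Gamma\bsh D$. A representation of $K$ defines an \emph{automorphic bundle} on $S$, with an invariant Hermitian metric.

Let $\omega$ be the Chern form of the canonical bundle $K_S$. It is a complete K\"ahler form, and we put $\vol(Z)=\int_Z\omega^{\dim Z}$, extended linearly to cycles. For irreducible $D$, the bisectional curvature on $X,W\in T$ is a negative constant times $|[X,\overline W]|^2$. In all cases $T_S$ and its exterior powers are Griffiths semi-negative.

Let $S^*$ be the Baily-Borel compactification, and let $\Sbar$ be a smooth projective toroidal compactification with simple normal crossing boundary $B$. Put $\Tbar=T_{\Sbar}(-\log B)$ and $L=K_{\Sbar}+B$.

\begin{proposition}[\cite{baily-borel}, \cite{mumford}, \cite{harris}, \cite{kollar-sub}]\label{facts}\leavevmode

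(1) Automorphic bundles have canonical extensions to $\Sbar$, compatible with tensor operations, and that of $T_S$ is $\Tbar$. In a local frame of the extension, the metric and its inverse are bounded by a power of $\log(1/|t|)$, where $t$ is a local equation of $B$.

(2) The real characteristic classes of the canonical extensions are represented, as currents, by the Chern-Weil forms of the invariant metrics. In particular such a class vanishes if its form vanishes on $D$.

(3) The bundle $L$ is the pull-back of an ample $\Qbb$-line bundle on $S^*$, and $\vol(Z)=L^{\dim Z}\cdot\overline Z$ for every subvariety $Z\subset S$.

(4) If every $\Qbb$-simple factor of $\Gbf$ has real rank at least $2$, then $S^*-S$ has codimension at least $2$, and holomorphic sections of automorphic bundles on $S$ are algebraic (Koecher's principle).
\end{proposition}

\begin{lemma}\label{mass}
Let $X$ be a smooth projective variety of dimension $m$, and let $f:X\to\Sbar$ be a morphism such that $X^\circ=f^{-1}(S)$ is dense. For $1\leq j\leq m$ let $L_j$ be the dual of a line subbundle of an exterior power of $f^*\Tbar$, and let $\alpha_j$ be its Chern form on $X^\circ$. Then $\alpha_j\geq0$, the $L_j$ are nef, and
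$$L_1\cdots L_m\geq\int_{X^\circ}\alpha_1\wedge\cdots\wedge\alpha_m.$$
\end{lemma}

\begin{proof}
Let $\sigma$ be a local generator of $L_j^{-1}$. By semi-negativity $u=\log\|\sigma\|$ is plurisubharmonic on $X^\circ$. Near the boundary $|u|=O(\log\log(1/|t|))$, by \ref{facts}(1). The maximum principle for $u+\epsilon\log|t|$ shows that $u$ is locally bounded above, so $u$ extends plurisubharmonically. The lower bound for $u$ shows that its Lelong numbers vanish. Hence $L_j$ is nef \cite{demailly}.

Let $A$ be ample, with a positive Chern form $\alpha$. Write $\alpha_j+\epsilon\alpha=\theta_j+dd^c\phi_j$, where $\theta_j$ is a K\"ahler form in the class of $L_j+\epsilon A$. The Bedford-Taylor product of the currents $\theta_j+dd^c\max(\phi_j,-k)$ is a positive measure of mass $\prod_j(L_j+\epsilon A)$. It equals $\bigwedge_j(\alpha_j+\epsilon\alpha)$ on open sets that exhaust $X^\circ$ as $k\to\infty$. Let $k\to\infty$ and then $\epsilon\to0$.
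\end{proof}

\begin{definition}\label{kuga}
Let $\Gbf$ be the derived group of a pure Shimura datum. Let $(V,\rho)$ be a rational representation of that datum of Hodge type $\{(-1,0),(0,-1)\}$, and let $V_\Zbb$ be a $\Gamma$-stable lattice. The associated \emph{Kuga variety} is the abelian scheme
$$M=(V_\Zbb\rtimes\Gamma)\bsh(V_\Rbb\times D)\longrightarrow S.$$
Following \cite{chen}, we call it \emph{$\rho$-rigid} if $V^{\Gbf}=0$.

A \emph{multisection} is an irreducible closed subvariety of $M$ that is dominant and generically finite over $S$. Its degree, discriminant and ramification density are those of the normalization of $S$ in its function field. Torsion multisections are special subvarieties.
\end{definition}

At $o$ we write $V_\Cbb=V^+\oplus V^-$, with $V^-=F^0$. Thus $V^+$ is the Lie algebra of the fiber. The space $\pfrak^+$ maps $V^-$ to $V^+$ and annihilates $V^+$.

\begin{theorem}\label{mordell-weil}
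Let $M$ be $\rho$-rigid and let $Y\to S$ be a connected cover.

(1) (Lang-N\'eron) The group $M(\Cbb(Y))$ is finitely generated.

(2) (Mok-To \cite{mok-to}) It is finite if $Y\to S$ is \'etale.
\end{theorem}

In (1) the trace is trivial because the monodromy group has finite index in $\Gamma$, and hence is Zariski dense in $\Gbf$.

\section{Ramification density and admissible domains}

\begin{definition}\label{density}
Let $\pi:Y\to S$ be a connected cover of degree $d$. Its ramification divisor is $R=\sum_i(m_i-1)R_i$, where $m_i\geq2$ is the ramification index along the prime divisor $R_i$. We put $\Disc(Y)=\pi_*R$ and $\eta(Y)=\vol(\Disc(Y))/(d\vol(S))$.
\end{definition}

By purity of the branch locus, $\eta(Y)=0$ if and only if $\pi$ is \'etale. For a tower $Y_2\to Y_1\to S$, transitivity of the different gives $\eta(Y_2)\geq\eta(Y_1)$, with equality if $Y_2\to Y_1$ is \'etale.

\begin{example}
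(1) Let $S$ be a compact Shimura curve. Take an \'etale cover of large degree, and a double cover of it branched at two points. These covers have $\eta\to0$, so (A) fails for curves.

(2) Part (A) also fails for topological branched covers, since one can branch a double cover along a small unknotted sphere of codimension two.

(3) Let $Y$ be a non-torsion multisection. The components of $[N]^{-1}Y$ have unbounded degree as $N$ grows, and they all have density $\eta(Y)$. So the lower bounds for the discriminant in \ref{main-theorem} have the right order in $d$.
\end{example}

For a plane $U\subset T$ define its \emph{null space}
$$\Ncal_U=\{W\in T:\ [X,\overline W]=0\text{ for all }X\in U\}.$$
The group $K$ is transitive on each closed $K_\Cbb$-orbit in the Grassmannian $\Gr(2,T)$, so $\dim\Ncal_U$ is constant on such an orbit.

\begin{definition}\label{admissible}
An irreducible domain $D$ is \emph{admissible} if the following conditions hold.

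(i) $D$ contains no totally geodesic complex hypersurface.

(ii) There is a finite set $\mathcal O$ of closed $K_\Cbb$-orbits $O\subset\Gr(2,T)$, on each of which $\dim\Ncal_U\geq2$, such that the subspaces $\wedge^2U\otimes\wedge^2\Ncal_U$, for $U\in O\in\mathcal O$, span $\wedge^2T\otimes\wedge^2T$.
\end{definition}

\begin{lemma}\label{list}
The domains listed in \ref{main-theorem}(A) are admissible.
\end{lemma}

\begin{proof}
By Onishchik's classification (see \cite{berndt-olmos}), the only irreducible Hermitian symmetric domains with a totally geodesic submanifold of real codimension two are the balls and the domains of type IV. This gives (i).

For (ii), let $U$ be a plane stable under a Borel subalgebra $\bfrak\subset\kfrak_\Cbb$. Its orbit $O$ is closed. The centralizer of $U$ in $\pfrak^-$ is $\bfrak$-stable, so its complex conjugate $\Ncal_U$ is stable under the opposite Borel subalgebra $\overline\bfrak$. Let $E_1$ and $E_2$ be the $K$-submodules of $\wedge^2T$ generated by $\wedge^2U$ and by $\wedge^2\Ncal_U$. Let $E$ be the $K$-submodule generated by $\wedge^2U\otimes\wedge^2\Ncal_U$. The line $\wedge^2U$ is a highest weight line, so it generates $E_1$ under $\overline\bfrak$. Since $\overline\bfrak$ preserves $\wedge^2\Ncal_U$, the Leibniz rule gives $E\supset E_1\otimes\wedge^2\Ncal_U$. Since $\kfrak_\Cbb$ preserves $E_1$, it then gives $E=E_1\otimes E_2$.

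For the types other than I, the module $\wedge^2T$ is irreducible. It is therefore enough to find one such $U$ with $\dim\Ncal_U\geq2$.

For $\mathrm{III}_g$ we have $T=\mathrm{Sym}^2\Cbb^g$. Take $U=\langle e_1^2,e_1e_2\rangle$; then $\Ncal_U=\mathrm{Sym}^2\Cbb^{g-2}$.

For $\mathrm{II}_k$ we have $T=\wedge^2\Cbb^k$. Take $U=\langle e_1\wedge e_2,e_1\wedge e_3\rangle$; then $\Ncal_U=\wedge^2\Cbb^{k-3}$.

For the exceptional types, the weights of $T$ correspond to the $16$ lines on a quartic del Pezzo surface, resp. the $27$ lines on a cubic surface. Orthogonal roots correspond to incident lines. A $\bfrak$-stable plane corresponds to two skew lines, and its null space to their common transversals. There are $2$, resp. $5$, of these.

For $\mathrm{I}_{p,q}$ we have $T=\Cbb^p\otimes\Cbb^q$, and $\wedge^2T$ has two non-isomorphic irreducible summands. They are the modules $E_1$ for $U=e_1\otimes\Cbb^2$ and for $U=\Cbb^2\otimes e_1$. The null spaces are $\Cbb^{p-1}\otimes\Cbb^{q-2}$ and $\Cbb^{p-2}\otimes\Cbb^{q-1}$. When $p,q\geq4$ all these tensor factors have dimension at least $2$, so $E_2=\wedge^2T$ in both cases.
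\end{proof}

We now deduce \ref{main-corollary} from \ref{main-theorem}.

\begin{proof}[Proof of the Corollary]
(1) Such a cover has degree at most $\vol(Z)/(c(D)\vol(S))$ and is \'etale over $S-Z$. The group $\pi_1(S-Z)$ is finitely generated, so it has finitely many subgroups of bounded index.

(2) By the Riemann existence theorem the action defines a connected cover $Y$. The multiplicity of a component of $Z$ in $\Disc(Y)$ is $d$ minus the number of cycles of its meridian, which is at most $\epsilon d$. Hence $\eta(Y)<c(D)$, and $Y$ is \'etale.

(3) The function field of the multisection defined by a point of $M(\Cbb(Y))$ is contained in $\Cbb(Y)$. This multisection has density at most $\eta(Y)$, so it is torsion. Now apply \ref{mordell-weil}(1).
\end{proof}

\section{Proof of the main theorem for Shimura varieties}

In this section $D$ is admissible, and all constants depend only on $D$.

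Fix $O\in\mathcal O$ and put $e=\dim\Ncal_U$ for $U\in O$. By \ref{facts}(1) the orbit defines a smooth subbundle $p:\Gcal\to\Sbar$ of $\Gr(2,\Tbar)$ with fiber $O$. Let $\Ucal\subset p^*\Tbar$ be the tautological bundle. We write $\xi$ both for $\det\Ucal^\vee$ and for its Chern form over $S$. By \ref{mass}, $\xi$ and $L$ are nef.

Over $S$, the Levi-Civita connection splits the tangent bundle of $\Gcal$ into a horizontal and a vertical part. By the curvature formula for a subbundle, $\xi$ is the sum of a positive definite form on the vertical part and a form on the horizontal part. The latter is a positive multiple of
$$W\longmapsto|[X_1,\overline W]|^2+|[X_2,\overline W]|^2,$$
where $X_1,X_2$ is an orthonormal basis of $U$. So the kernel of $\xi$ is the horizontal lift of $\Ncal_U$, and $\xi$ has constant rank $a=\dim\Gcal-e$. Put
$$\Omega_O=p_*(\xi^a)\cdot L^{e-2}\in H^{2n-4}(\Sbar,\Rbb),\qquad \Omega=\sum_{O\in\mathcal O}\Omega_O.$$

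\begin{lemma}\label{classes}
(1) We have $p_*(\xi^{a+1})=0$, and $\Omega_O\cdot L=\kappa_OL^{n-1}$ for a constant $\kappa_O>0$.

(2) The class $\Omega_O$ has non-negative degree on effective cycles of dimension $n-2$.

(3) Let $Y'\to\Sbar$ be generically finite of degree $d$, with $Y'$ smooth, projective and irreducible. For every $\Qbb$-divisor $E$ on $Y'$,
$$E^2\cdot\Omega_O\leq\kappa_O\frac{(E\cdot L^{n-1})^2}{d\vol(S)}.$$
\end{lemma}

\begin{proof}
(1) The class $p_*(\xi^j)$ is a characteristic class, whose Chern-Weil form is the fiber integral of the form $\xi^j$. The form $\xi^{a+1}$ is zero. The fiber integral of $\xi^a\wedge\omega^{e-1}$ is an invariant $(n-1,n-1)$-form. As $D$ is irreducible, it equals $\kappa_O\omega^{n-1}$, and $\kappa_O>0$ because $\xi^a\wedge\omega^e>0$. Now apply \ref{facts}(2).

(2) This follows from the nefness of $\xi$ and $L$.

(3) We have $E\cdot E'\cdot\Omega_O=E\cdot E'\cdot\xi^aL^{e-2}$, computed on the irreducible projective variety $\Gcal\times_{\Sbar}Y'$. The Hodge index theorem for a product of nef classes gives $(E^2\Omega_O)(L^2\Omega_O)\leq(E\cdot L\cdot\Omega_O)^2$. Conclude by (1).
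\end{proof}

Let $Z\subset S$ be an irreducible hypersurface. At a smooth point with tangent hyperplane $H$, its second fundamental form $\II$ is a symmetric bilinear form on $H$ with values in $T_S/H$.

\begin{lemma}\label{codazzi}
There is $c_0>0$ such that $\int_Z|\II|^2\omega^{n-1}\geq c_0\vol(Z)$ for all $Z$.
\end{lemma}

\begin{proof}
We may assume that the integral is finite. Let $\Pbb\to S$ be the bundle of hyperplanes in $T_S$, and let $\Hcal\subset T_S$ be the tautological subbundle on $\Pbb$. Let $\beta$ be the second fundamental form of $\Hcal$ for the pulled-back connection. It is a $1$-form on $\Pbb$ with values in $\Hom(\Hcal,T_S/\Hcal)$, and it vanishes on horizontal vectors. The Codazzi equation says that $d^\nabla\beta=\Theta$, where $\Theta$ is the corresponding block of the curvature of $T_S$.

At a point $H\in\Pbb$, let $\Theta_H$ be the restriction of the $2$-form $\Theta$ to $H$. If $\Theta_H=0$, then $H$ is a Lie triple system, contrary to \ref{admissible}(i). By homogeneity and compactness, $|\Theta_H|^2\geq b$ for a constant $b>0$.

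Apply the conjugate Hodge star of $H$ to $\Theta_H$, and extend the result by the orthogonal projection $T_S\to H$. After scaling, this gives an invariant horizontal $(2n-4)$-form $\tau$ on $\Pbb$, with values in the dual of $\Hom(\Hcal,T_S/\Hcal)$, such that $\Theta\wedge\tau$ restricts to $|\Theta_H|^2\omega^{n-1}$ on $H$. The scalar form $\sigma=\beta\wedge\tau$ satisfies
$$d\sigma=\Theta\wedge\tau-\beta\wedge d^\nabla\tau.$$
The forms $\tau$ and $d^\nabla\tau$ are bounded, by invariance. Since $\tau$ is horizontal, $d^\nabla\tau$ has vertical degree at most one.

Let $\widehat Z\subset\Pbb$ be the closure of the Gauss lift of the smooth locus of $Z$. On this lift $\beta$ restricts to $\II$, and the vertical part of the lift of a unit vector has size $O(|\II|)$. So on $\widehat Z$, for the metric of $Z$,
$$|\sigma|\leq C|\II|,\qquad \bigl|d\sigma-|\Theta_H|^2\omega^{n-1}\bigr|\leq C(|\II|+|\II|^2).$$
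As $S$ is complete, there are compactly supported smooth functions $0\leq\chi_j\leq1$ tending to $1$ with $\sup|d\chi_j|\to0$. Stokes' theorem on the analytic set $\widehat Z$ gives $\int_{\widehat Z}d(\chi_j\sigma)=0$. Since $Z$ has finite volume, we get in the limit
$$b\vol(Z)\leq C'\int_Z(|\II|+|\II|^2)\,\omega^{n-1}\leq\frac b2\vol(Z)+C''\int_Z|\II|^2\omega^{n-1}.\qedhere$$
\end{proof}

\begin{proposition}\label{normal}
There is $c_1>0$ with the following property. Let $Z'$ be a smooth irreducible projective variety, and let $f:Z'\to\Sbar$ be generically finite onto the closure of a hypersurface $Z\subset S$. Let $N$ be a line bundle on $Z'$, and let $\nu:f^*\Tbar\to N$ be a homomorphism whose kernel is generically the tangent space of $Z$. Then
$$N\cdot f^*\Omega\geq c_1\,(f^*L)^{n-1}.$$
\end{proposition}

\begin{proof}
Fix $O\in\mathcal O$. The planes in $O$ span $T$, because $T$ is irreducible. So on $\Gcal\times_{\Sbar}Z'$ the restriction $\nu|_{\Ucal}$ is a non-zero section of $\Ucal^\vee\otimes N=\Ucal\otimes\xi\otimes N$. On a smooth modification it generates a line subbundle $\zeta^{-1}\subset\Ucal$, whose general fiber is $U\cap\ker\nu$, and $N+\xi-\zeta$ is effective. We intersect with the product of nef classes $\xi^aL^{e-2}$, and use \ref{classes}(1) and then \ref{mass}:
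\begin{equation}\label{first}
N\cdot f^*\Omega_O\ \geq\ \zeta\cdot\xi^a\cdot L^{e-2}\ \geq\ \int\zeta\wedge\xi^a\wedge\omega^{e-2}.
\end{equation}

The integrand is non-negative. We estimate it at a point $(z,U)$, where $z$ is a smooth point of $Z$ with tangent hyperplane $H$. Call $(H,U)$ \emph{good} if neither $U$ nor $\Ncal_U$ lies in $H$, and assume this. Let $X$ be a unit vector in $U\cap H$, and let $W_1,\dots,W_{e-1}$ be an orthonormal basis of $\Ncal_U\cap H$.

The tangent space at $(z,U)$ is $H\oplus T_UO$, of dimension $a+e-1$. On it the form $\xi$ has kernel $\Ncal_U\cap H$, hence rank $a$. So the density of the integrand, with respect to $\omega^{n-1}$ and the invariant measure on $O$, is
$$j(H,U)\sum_k\zeta(W_k,\overline{W_k}).$$
Here $\zeta$ is read as a Hermitian form, and $j$ is a positive continuous function of the good pair alone.

The line bundle $\zeta^{-1}$ is a subbundle of the semi-negative bundle $T_S$. So, up to a fixed positive factor, $\zeta(W,\overline W)$ is at least the squared length of the component of $\nabla_WX$ orthogonal to $X$. The field $X$ is everywhere tangent to $Z$, so the component of $\nabla_WX$ normal to $Z$ is $\II(X,W)$. Absorbing the factor into $j$ and summing \eqref{first} over $O$, we obtain
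\begin{equation}\label{second}
N\cdot f^*\Omega\geq\deg(f)\int_ZQ(H,\II)\,\omega^{n-1}.
\end{equation}
Here, for a hyperplane $H\subset T$ and a symmetric bilinear form $\Psi:H\times H\to T/H$, we have put
$$Q(H,\Psi)=\sum_{O\in\mathcal O}\ \int_{\{U\in O:\ (H,U)\text{ good}\}}j(H,U)\sum_k|\Psi(X,W_k)|^2\,dU.$$

We claim that $Q(H,\Psi)=0$ implies $\Psi=0$. Let $\iota:\wedge^2T\to H$ be the contraction with a linear equation of $H$; it is surjective. If $Q(H,\Psi)=0$, then the linear form
$$u\otimes w\longmapsto\Psi(\iota u,\iota w)$$
vanishes on $\wedge^2U\otimes\wedge^2\Ncal_U$ for every good pair. It also vanishes there for the other pairs, since then $\iota$ annihilates one of the two factors. By \ref{admissible}(ii) it is zero, and the claim follows.

By Fatou's lemma $Q$ is lower semi-continuous. It therefore has a positive minimum on the compact set of pairs $(H,\Psi)$ with $|\Psi|=1$. The proposition now follows from \eqref{second}, \ref{codazzi} and \ref{facts}(3).
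\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}(A)]
By \ref{list} the domain is admissible. Let $\Ybar\to\Sbar$ be the normalization of $\Sbar$ in $\Cbb(Y)$, and let $B_Y$ be the reduced preimage of $B$. We keep the names $R_i$ and $R$ for the closures of these divisors. The Riemann-Hurwitz formula reads $K_{\Ybar}+B_Y=L+R$. Choose a projective log resolution $Y'$ of $(\Ybar,B_Y+R)$, and let $R_i'$ be the strict transform of $R_i$.

For a Weil divisor $E$ on $\Ybar$, let $E^*$ be its numerical pull-back in the sense of Mumford, taken in the two-dimensional local rings of $\Ybar$. That is, we add to the strict transform the unique rational combination of the exceptional divisors with center of codimension two such that the sum has degree zero on the general fibers of these divisors over their centers.

The class $\Omega$ comes from $\Sbar$. Its restriction to an exceptional prime divisor $F$ is thus a multiple of the class of the general fiber if the center of $F$ has dimension $n-2$, and is zero otherwise. Hence
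\begin{equation}\label{orthogonal}
E^*\cdot F\cdot\Omega=0,\qquad F\cdot L^{n-1}=0.
\end{equation}

Fix $i$, and define a $\Qbb$-divisor $\Delta_i$ with push-forward $B_Y$ by
$$K_{Y'}+R_i'+\Delta_i=L+R^*+R_i^*.$$
Consider a prime divisor of $R_i'$ that is not contracted in $\Ybar$. Its coefficient in $\Delta_i|_{R_i'}$ is a coefficient of the different of the reduced curve $R_i+B_Y$ on a normal surface germ. Such a coefficient is always non-negative, and it is at least $1$ at a point where the curve has two or more branches \cite[\S\S2.2, 3.3]{kollar-book}. Let $B_i$ be the reduced preimage of $B$ in $R_i'$. We conclude that $\Delta_i|_{R_i'}-B_i$ is effective up to contracted divisors. The class $\Omega$ has degree zero on the contracted ones. So by \ref{classes}(2),
$$(\Delta_i|_{R_i'}-B_i)\cdot\Omega\geq0.$$

Pull-back of logarithmic forms is a map from $\Omega^{n-1}_{\Sbar}(\log B)=\Tbar\otimes L$ to $K_{R_i'}+B_i$. It gives a homomorphism $\nu$ as in \ref{normal}, with values in
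$$N_i=K_{R_i'}+B_i-L=(R^*+R_i^*)|_{R_i'}-(\Delta_i|_{R_i'}-B_i).$$
Put $v_i=R_i'\cdot L^{n-1}$. From \ref{normal} and \eqref{orthogonal} we get
$$c_1v_i\leq N_i\cdot\Omega\leq(R^*+R_i^*)\cdot R_i'\cdot\Omega=(R^*+R_i^*)\cdot R_i^*\cdot\Omega.$$
Put $r=\sum_i(m_i-1)v_i=\vol(\Disc(Y))$ and $\kappa=\sum_O\kappa_O$. We multiply the last inequality by $m_i-1$, sum over $i$, and apply \ref{classes}(3):
$$c_1r\leq(R^*)^2\Omega+\sum_i(m_i-1)(R_i^*)^2\Omega
\leq\kappa\,\frac{r^2+\sum_i(m_i-1)v_i^2}{d\vol(S)}\leq2\kappa\,r\,\eta(Y).$$
If $Y$ is not \'etale then $r>0$, and so $\eta(Y)\geq c_1/(2\kappa)$.
\end{proof}

\section{Proof of the main theorem for Kuga varieties}

We now work under the hypotheses of \ref{main-theorem}(B). Write $D=\prod_iD_i$ with $D_i$ irreducible of dimension $n_i$. Let $G_i$ be the corresponding non-compact simple factor of $G$, and put $T_i=T_oD_i$.

The highest root $\gamma_i$ of $T_i$ defines a homomorphism $SU(1,1)\to G_i$ and a holomorphic geodesic disc $\mathbb D_i\subset D$ through $o$. On this disc an automorphic bundle splits, holomorphically and orthogonally, into homogeneous line bundles. We say that such a line bundle has \emph{weight} $w$ if its sections are holomorphic functions $h$ with norm $|h(z)|(1-|z|^2)^{w/2}$.

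The weight of the canonical bundle of $D$ is $p_i=\sum_\alpha\langle\alpha,\gamma_i^\vee\rangle$, the sum being over the roots of $T_i$. So $2\leq p_i\leq2n_i$. For the Siegel space of genus $g$ it equals $g+1$.

Let $Z$ be an effective divisor on $S$. For almost every $g\in G$ we can pull $Z$ back to the disc $g\mathbb D_i$. Let $N_i(Z,g)$ be the sum of $\log^+\frac1{2|z|}$ over the points $z$ of this pull-back, counted with multiplicities. Put
$$J=-\tfrac12\log\tfrac34,\qquad\deg_iZ=\frac1{p_iJ}\int_{\Gamma\bsh G}N_i(Z,g)\,dg,$$
where $dg$ is the Haar probability measure. We have the Crofton formula
\begin{equation}\label{crofton}
\sum_i\frac{n_i}{n}\deg_iZ=\frac{\vol(Z)}{\vol(S)}.
\end{equation}
Indeed, the same averages make sense for a positive $(1,1)$-form $\alpha$, and $N_i(\omega,g)=p_iJ$. Since $T_i$ is irreducible under $K$, Schur's lemma shows that $\deg_i\alpha$ is the mean over $S$ of $\frac1{n_i}\tr(\alpha|_{T_i})$. Also $\alpha\wedge\omega^{n-1}=\frac1n\tr(\alpha)\,\omega^n$. By Fubini's theorem the computation applies to currents of integration as well.

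\begin{lemma}\label{jensen}
Let $\Phi$ be a bounded holomorphic section of an automorphic bundle $E$ that vanishes along an effective divisor $Z$. Let $t\in E_o^\vee$ be a projection onto a line of weight $w$ along $\mathbb D_i$. If the function $f(g)=\langle t,g^{-1}\Phi(go)\rangle$ on $\Gamma\bsh G$ is not identically zero, then $p_i\deg_iZ\leq w$.
\end{lemma}

\begin{proof}
The function $u=\log|f|$ is bounded above, and it is finite almost everywhere because $f$ is real analytic. Choose $h\in SU(1,1)$ with $h\cdot0=\frac12$. Let $Au(g)$ be the mean of $u(gkh)$ over the rotations $k\in SU(1,1)$. Jensen's formula on $g\mathbb D_i$ gives
$$Au(g)-u(g)\geq N_i(Z,g)-wJ.$$
The truncations $u_m=\max(u,-m)$ are bounded, so $\int(Au_m-u_m)\,dg=0$ by invariance of $dg$. Moreover $Au_m\geq\max(Au,-m)\geq u_m-|w|J$. Fatou's lemma gives $\int(Au-u)\,dg\leq0$, and the lemma follows.
\end{proof}

\begin{lemma}\label{scalar}
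If $F$ is a non-zero bounded holomorphic section of $K_S^{\otimes k}$, then $\deg_i(\dv F)=k$ for all $i$.
\end{lemma}

\begin{proof}
By \ref{jensen} we have $\deg_i(\dv F)\leq k$. By \ref{facts}(3) and (4), $L^{n-1}$ has degree zero on each component of $B$, so $\vol(\dv F)=k\vol(S)$. Then \eqref{crofton} forces equality for each $i$.
\end{proof}

Now fix a multisection of degree $d$. Let $\pi:Y\to S$ be the normalization of $S$ in its function field, and let $P\in M(\Cbb(Y))$ be the tautological point. It is a morphism outside a subset of codimension two, and its $d$ local branches over $S$ are distinct.

Let $\mathcal L=(V\otimes\mathcal O_S)/F^0$ be the Lie algebra bundle of $M$. The Gauss-Manin connection induces a linear map $\theta:F^0\to\Omega^1_S\otimes\mathcal L$, given at $o$ by the action of $\pfrak^+$. Its cokernel $\Wcal$ is an automorphic bundle.

Lift a local logarithm of $P$ to a holomorphic function $\tilde z$ with values in $V_\Cbb$. The class $\delta$ of $d\tilde z$ in $\Wcal$ does not depend on the choices. This is Griffiths' infinitesimal invariant of $P$.

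At a general point of a ramification divisor of index $m$, the map $\pi$ has the form $(u,s_2,\dots,s_n)\mapsto(s_1=u^m,s_2,\dots,s_n)$. So $\delta$ has a pole of order at most $m-1$ in $u$. The product of the $d$ branches of $\delta$ is therefore a section
\begin{equation}\label{norm}
\mathrm{Nm}(\delta)\in H^0\bigl(S,\ \mathrm{Sym}^d\Wcal\otimes\mathcal O_S(\Disc(Y))\bigr),
\end{equation}
extended across codimension two by Hartogs' theorem.

\medskip

We next construct components of $\Wcal$ of negative weight. Fix $i$, and consider the action on $V_\Cbb$ of the group $SU(1,1)$ attached to $\gamma_i$. A root vector $X_{\gamma_i}$ has square zero on $V_\Cbb$. So $V_\Cbb=V_0\oplus V_1$, where the action on $V_0$ is trivial and $V_1$ is a multiple of the standard representation. We have $V_1\cap V^+=X_{\gamma_i}V^-$, and this part of $\mathcal L$ has weight $-1$.

Let $X\in T$ commute with this $SU(1,1)$. Then $X$ has weight $0$ and preserves $V_0$ and $V_1$. It annihilates $V_1\cap V^+$, which generates $V_1$. Hence $XV_\Cbb\subset V_0$.

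Let $\ell$ be a linear form on $V^+$ that vanishes on $V_0\cap V^+$. By what we have just seen, $X\otimes\ell$ annihilates the image of $\theta$. It thus defines a linear form $t$ on $\Wcal_o$. If $t\neq0$, it is a projection onto a line of weight $-1$ along $\mathbb D_i$. We call $t$ a \emph{negative component for $D_i$}.

\begin{proposition}\label{nonzero}
If $Y\to S$ is ramified, then there are an index $i$ and a negative component $t$ for $D_i$ such that $\langle t,g^{-1}\delta\rangle$ is not identically zero on any branch.
\end{proposition}

\begin{proof}
The expression $\langle t,g^{-1}\delta\rangle$ is a real analytic function on a principal $K$-bundle over a dense Zariski open subset of $Y$. This bundle is connected. So it suffices to find one branch on which the function is not identically zero.

We use the coordinates above near a general point of a ramification divisor. Let $z$ be a local logarithm of $P$, and put
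$$z'=z(e^{2\pi\sqrt{-1}/m}u,s_2,\dots,s_n)-z(u,s_2,\dots,s_n).$$
Then $z'$ vanishes for $u=0$, and it is not identically zero because the branches of $P$ are distinct. It is a logarithm of a point $P'\in M(\Cbb(Y_1))$, for some connected cover $Y_1$.

Write $V_\Rbb=V^c\oplus V^{nc}$, where $V^c$ is the subspace fixed by all the $G_i$. This is a decomposition of variations of real Hodge structures, so it induces $\mathcal L=\mathcal L^c\oplus\mathcal L^{nc}$. We first show that the component of $z'$ in $\mathcal L^{nc}$ is non-zero.

The stabilizer of a rational vector of $V^c$ is a $\Qbb$-subgroup containing all the $G_i$, hence is $\Gbf$. So $V^c\cap V_\Zbb=0$ by $\rho$-rigidity. Suppose that $z'$ takes values in $\mathcal L^c$. Then so do all its analytic continuations. Two of them at the same point of $Y_1$ differ by an element of $V^c\cap V_\Zbb$, so $z'$ is single-valued on a dense Zariski open subset of $Y_1$. For each $N\geq1$, $\exp(z'/N)$ is then a section of the finite \'etale cover $[N]^{-1}P'$, and hence is algebraic. Thus $P'$ is divisible by every $N$ in $M(\Cbb(Y_1))$, and $P'=0$ by \ref{mordell-weil}(1). This is a contradiction.

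The component of $z'$ in $\mathcal L^{nc}$ therefore has the form $u^k(v+O(u))$, with $k\geq1$ and with $v\neq0$ at a general point of $\{u=0\}$. In the corresponding summand of $\Wcal$, the difference of the two branches of $\delta$ is the class of
\begin{equation}\label{leading}
\tfrac km\,u^{k-m}\bigl(ds_1\otimes v+O(u)\bigr).
\end{equation}
Choose $i$ such that $v$ is not fixed by $G_i$. This is an open condition on the point.

We claim that, at a general point, there is $j$ such that $ds_1|_{T_j}\neq0$ and such that either $j\neq i$ or $D_i$ has rank at least $2$. Otherwise $D_i$ has rank one, and the divisor $\{s_1=0\}$ is tangent to the fibers of $D\to D_i$ on an open set. The preimage in $D$ of the branch divisor then contains a whole fiber. By the rank hypothesis, the $\Qbb$-simple factor containing $G_i$ has another non-compact real factor, so the $\Gamma$-orbits in $D_i$ are dense. The preimage of the branch divisor is closed and $\Gamma$-stable, so it would be all of $D$. This proves the claim.

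Move the point to $o$, and choose $0\neq X\in T_j$ commuting with the group $SU(1,1)$ attached to $\gamma_i$. If $j\neq i$ any vector will do. If $j=i$, take a root vector for a root strongly orthogonal to $\gamma_i$. Since $T_j$ is irreducible, the function $k\mapsto ds_1(kX)$ on $K$ is not identically zero.

The $K$-translates of $X_{\gamma_i}V^-$ span $T_iV^-$. If $v$ were orthogonal to this space for the Hodge metric, it would be annihilated by $\overline{T_i}$. It is also annihilated by $T_i$, so it would be fixed by $G_i$. Hence there is a form $\ell$ as above such that $k\mapsto\ell(k^{-1}v)$ is not identically zero.

Both functions are real analytic on the connected group $K$, so their product is non-zero at some $k$. By \eqref{leading}, for $t=X\otimes\ell$ the function $\langle t,g^{-1}\delta\rangle$ cannot vanish identically on both branches.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}(B)]
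If $Y\to S$ is \'etale, then $P$ is torsion by \ref{mordell-weil}(2), and the multisection is special. Suppose that $Y$ is ramified, and take $i$ and $t$ as in \ref{nonzero}.

By \ref{facts}(3) there is a non-zero section $F$ of some $K_S^{\otimes k}$ with $\dv F\geq\Disc(Y)$. By \eqref{norm}, the section $\Phi=F\cdot\mathrm{Nm}(\delta)$ is holomorphic and vanishes along $\dv F-\Disc(Y)$. By \ref{facts}(4), $F$ and $\Phi$ have at most poles along $B$. We multiply $F$ by a high power of a non-zero section of a multiple of $L$ that vanishes on $B$, and change $k$ accordingly. By \ref{facts}(1), both $F$ and $\Phi$ are then bounded.

The form $t^d$ defines a component of $K_S^{\otimes k}\otimes\mathrm{Sym}^d\Wcal$ of weight $kp_i-d$ along $\mathbb D_i$. On $\Phi$ it gives the product of $F$ with the $d$ branches of $\langle t,g^{-1}\delta\rangle$, which is not identically zero. By \ref{jensen},
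$$p_i\deg_i\bigl(\dv F-\Disc(Y)\bigr)\leq kp_i-d.$$
By \ref{scalar} this means $\deg_i\Disc(Y)\geq d/p_i$. Finally \eqref{crofton} gives
$$\eta(Y)\geq\frac{n_i}{n\,p_i}\geq\frac1{2n}.$$
In the Siegel case $n_i=n$ and $p_i=g+1$, which gives the last assertion.
\end{proof}

\end{document}
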